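\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\St}{\mathsf{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\reg}{{\rm reg}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\title{Leapfrogging without symmetry: bundles of vortex filaments for the
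three-dimensional Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jerrard and Smets justified the leapfrogging of vortex rings for the
Gross--Pitaevskii equation under the assumption of axial symmetry. We remove
the symmetry, from the solution and from the filaments. For all well-prepared
data, a bundle of filaments at mutual distance $|\log\eps|^{-1/2}$, braided
around an arbitrary smooth closed binormal flow, obeys an explicit
Schr\"odinger system. We also derive the Klein--Majda--Damodaran law for
anti-parallel filaments, and prove that leapfrogging can be unstable in three
dimensions.
\end{abstract}

\section{Introduction}

This paper describes the motion of several quantized vortex filaments lying
close to one another, for solutions $u:\R^3\times\R\to\C$ of
\begin{equation}\tag{GP}
i\Lambda\,\partial_s u+\Delta u+\frac1{\eps^2}u(1-|u|^2)=0,
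\qquad \Lambda:=|\log\eps|,
\end{equation}
on which no symmetry is imposed. The factor $\Lambda$ is a choice of time
unit. The Cauchy problem is globally well posed \cite{Ge} for data of finite
energy
\[
E_\eps(u):=\int_{\R^3}\frac{|\nabla u|^2}2+\frac{(1-|u|^2)^2}{4\eps^2},
\]
and $E_\eps$ is conserved. As $\eps\to0$, the current\footnote{For $a,b\in\C$
we write $(a,b)={\rm Re}(a\bar b)$.} $j=j(u):=(iu,\nabla u)$ behaves like the
velocity of an ideal incompressible fluid, with vorticity
$\omega=\omega(u):=\curl j$.

Two effects govern a family of neighbouring filaments. Each one moves along
its binormal at a speed equal to its curvature, and for two filaments at
distance $\rho$ these velocities differ by an amount of order $\rho$. They also
turn around each other, at a speed of order $1/(\Lambda\rho)$. The two effects
balance when $\rho$ is of order
\[
h:=\Lambda^{-1/2}.
\]
For coaxial rings the balance produces the leapfrogging predicted by Helmholtz
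\cite{He}. Jerrard and Smets \cite{JSleap} proved that it occurs for
axisymmetric solutions of (GP). Leapfrogging has since been constructed for the
Euler equation \cite{DDMW,GHH}, again within the axisymmetric class.

Less is known without symmetry. Jerrard \cite{Je} treated one circular
filament. Jerrard and Smets \cite{JSpar} derived the system of Klein, Majda and
Damodaran \cite{KMD} for filaments of equal orientation near the straight axis
of a cylinder, and left the anti-parallel case open. Recently del Pino,
Juneman, Musso and Wei \cite{DJMW} constructed particular solutions of (GP)
with a single filament following any smooth closed embedded binormal flow. The
energy of nearly parallel filaments has been computed in the static setting,
near a line in \cite{CJ} and near a curve in \cite{RSS}.

Here we obtain the dynamics of any fixed number of interacting filaments near
an arbitrary moving closed curve, for all well-prepared initial data.

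\subsection{Reference vortex bundles}

A \emph{bundle} on a time interval $[0,S_0]$ consists of three smooth objects.
\begin{itemize}
\item A moving closed curve $\gamma_0(s,z)$, $z\in\R/L\Z$, parametrized by
arclength, with tangent $\tau_0$ and curvature vector $k_0$. We call it the
\emph{carrier}.
\item A finite union $\T$ of oriented circles, and a locally isometric covering
$\varpi:\T\to\R/L\Z$ with $n$ sheets. We write $\kappa:=\varpi'=\pm1$.
\item A vector $b(s,\sigma)$, $\sigma\in\T$, normal to the carrier at
$z=\varpi(\sigma)$.
\end{itemize}
The filaments $\Gamma(s)$ are parametrized by
\begin{equation}\label{eq:bundle}
\gamma(s,\sigma):=\gamma_0(s,\varpi(\sigma))+h\,b(s,\sigma).
\end{equation}
Since the covering is arbitrary, the $n$ strands may form any closed braid.
We measure the regularity of a bundle by a constant $K_0$ such that
\begin{equation}\tag{$H$}\label{H}
\begin{gathered}
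K_0^{-1}\le L\le\Lambda^{3/4},\qquad n\le K_0,\qquad
|\gamma_0(s,z)-\gamma_0(s,z')|\ge K_0^{-1}{\rm dist}(z,z'),\\
|b(s,\sigma)-b(s,\sigma')|\ge K_0^{-1}\quad
\text{if }\sigma\ne\sigma'\text{ and }\varpi(\sigma)=\varpi(\sigma'),\\
|b|\le K_0,\qquad|\partial^\alpha\gamma_0|+|\partial^\alpha b|\le K_0
\quad\text{for }1\le|\alpha|\le N_0,
\end{gathered}
\end{equation}
where $N_0$ is a sufficiently large absolute integer.

Let $\tau$ and $k$ be the unit tangent and the curvature vector of $\Gamma$,
let $d$ be the distance to $\Gamma$, and let $\delta_\Gamma$ be the vector
measure $\varphi\mapsto\int_\Gamma\varphi\cdot\tau$. The vector potential and
the Biot--Savart field of $\Gamma$ are
\[
\A(x):=\frac12\int_\T\frac{\partial_\sigma\gamma}{|x-\gamma|}\,d\sigma,
\qquad v:=\curl\A,
\]
so that $\curl v=2\pi\delta_\Gamma$. Outside $\Gamma$ we have $v=\nabla\Theta$,
where $\Theta$ is half the solid angle subtended by $\Gamma$ and $e^{i\Theta}$
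is single valued. Near $\Gamma$,
\[
\A=-\ba\log d+\A^\reg
\]
with $\ba$ and $\A^\reg$ of class $C^6$ (Appendix \ref{app:A}). We set
$v^\reg:=\curl\A^\reg$. The values of $\A^\reg$ and $v^\reg$ on $\Gamma$ do not
depend on the decomposition.

Let $f_\eps(|y|)e^{i\theta}$ be the planar vortex of degree one. Its energy in
a disc of radius $\rho$ is $\pi\log(\rho/\eps)+c_*+O(\eps^2/\rho^2)$, where
$c_*$ is the constant of Bethuel, Brezis and H\'elein \cite{BBH,Mi}. We define
\[
\Lambda_*:=\Lambda+\frac{c_*}\pi,\qquad
H_\eps(\Gamma):=\pi\Lambda_*|\Gamma|+\pi\int_\Gamma\A^\reg\cdot\tau .
\]
For coaxial rings this is, up to a factor $2\pi$, the Hamiltonian of
\cite{JSleap}. Vorticities are compared in the flat norm
\[
\|\nu\|_\flat:=\sup\big\{\langle\nu,\varphi\rangle:\
\varphi\in C_c^\infty(\R^3,\R^3),\ |\varphi|\le1,\ |\curl\varphi|\le1\big\}.
\]
To an initial datum $u^0$ we associate
\[
\Sigma:=\big[E_\eps(u^0)-H_\eps(\Gamma(0))\big]^+
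+\Lambda\,\|\omega(u^0)-2\pi\delta_{\Gamma(0)}\|_\flat .
\]
A family of data is \emph{well prepared} if $\Sigma\to0$ as $\eps\to0$. These
are the orders of accuracy required in \cite[Theorem 1]{JSleap}. Such data
exist.

\begin{lem}\label{lem:data}
Under \eqref{H} and for small $\eps$, there is $u^0$ with
$\Sigma\le\Lambda^{-5}$.
\end{lem}

\subsection{The system governing a bundle}

Write $\nabla_s$ and $\nabla_z$ for derivatives followed by projection on the
normal plane of the carrier. The law that we shall derive is
\begin{equation}\tag{LF}\label{LF}
\nabla_sb=\kappa\,\tau_0\times\big(\nabla_z^2b+(k_0\cdot b)k_0\big)
+2\sum_{b'}\kappa'\,\frac{\tau_0\times(b-b')}{|b-b'|^2}+\mathbf f,
\qquad
\mathbf f:=\frac{\kappa\,\tau_0\times k_0-\partial_s\gamma_0}{h}.
\end{equation}
The sum runs over the other $n-1$ strands above the same point $z$. The first
term is the linearized binormal flow and the second is the point vortex
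interaction in each normal plane. The last one vanishes when $\kappa\equiv1$
and the carrier solves the binormal flow $\partial_s\gamma_0=\tau_0\times k_0$.
As a semilinear Schr\"odinger system in one dimension, \eqref{LF} is locally
well posed in $H^q$, $q\ge1$, for data without collisions.

Suppose that the carrier is a horizontal circle of radius $\varrho$ which
translates vertically, and that the covering is trivial. Encode the $j$-th
strand by $\psi_j:=b\cdot e_3+i\,b\cdot e_r$. Then \eqref{LF} reads
\begin{equation}\label{eq:circle}
\partial_s\psi_j=\alpha_j
+i\kappa_j\Big(\partial_z^2\psi_j+\frac{i\,{\rm Im}\,\psi_j}{\varrho^2}\Big)
+2i\sum_{l\ne j}\kappa_l\frac{\psi_j-\psi_l}{|\psi_j-\psi_l|^2},
\end{equation}
with $\alpha_j=\mathbf f\cdot e_3$. If $\kappa_j=1$, $\alpha_j=0$ and the
$\psi_j$ do not depend on $z$, this is the leapfrogging system, generated by
the Hamiltonian $W$ of \cite[Remark 1]{JSleap}. In particular, for $\varrho=1$
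and two rings $\psi_1=-\psi_2=w$,
\begin{equation}\label{eq:two}
\partial_sw=i\Big(\partial_z^2w+\frac{w-\bar w}2+\frac1{\bar w}\Big).
\end{equation}
The solutions of \eqref{eq:two} that are independent of $z$ conserve
$\log|w|^2+({\rm Im}\,w)^2$ and turn periodically around the origin. We call
them \emph{leapfrogging orbits}.

System \eqref{LF} approximates the desingularized Biot--Savart law of the
vortex filament model, which was derived formally from (GP) in \cite{BN}. The
defect of a bundle with respect to that law is
\begin{equation}\label{eq:R}
R:=\text{the part normal to $\Gamma$ of}\quad
\partial_s\gamma-\frac{\Lambda_*}\Lambda\,\tau\times k
-\frac2\Lambda\,v^\reg(\gamma).
\end{equation}
We also need the stretching rate
$\lambda:=\partial_s\log|\partial_\sigma\gamma|$, and we set
\[
R_*:=\sup\big(|R|+|\partial_sR|\big),\qquad\lambda_*:=\sup|\lambda|.
\]

\begin{lem}\label{lem:res}
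Assume \eqref{H} and \eqref{LF}, with $|\mathbf f|+|\partial_s\mathbf f|\le K_0$.
Then, with $C=C(K_0)$,
\[
R_*\le C\,\frac{\log\Lambda}\Lambda,\qquad
\lambda_*\le C\big(h\sup(|k_0|+|\partial_sk_0|)+h^2\big).
\]
\end{lem}

\subsection{Statement of the main results}

We first state three asymptotic results, and then the estimate at fixed $\eps$
from which they follow. We write $u^s$ for the solution of (GP) at time $s$.

\begin{thm}[Bundles around a binormal flow]\label{thm:1}
Let $\gamma_0$ be a smooth binormal flow of embedded closed curves on
$[0,S_0]$. Let $b$ be a smooth solution of \eqref{LF} without collisions, over
any finite covering with $\kappa\equiv1$, and define $\Gamma(s)$ by
\eqref{eq:bundle}. For every well-prepared family of data and small $\eps$,
\[
\sup_{0\le s\le S_0}\|\omega(u^s)-2\pi\delta_{\Gamma(s)}\|_\flat
\le C\Big(h\sqrt\Sigma+\frac{\log\Lambda}\Lambda\Big)=o(h).
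\]
\end{thm}

An error $o(h)$ resolves the individual strands. For a circular carrier one
recovers the leapfrogging law of \cite{JSleap}, but the data need not be
symmetric and the rings need not be round.

Strands of opposite orientations have opposite binormal velocities, so they
stay together only if the carrier has curvature $O(h)$. This is the situation
of two large rings colliding head on.

\begin{thm}[Strands of both orientations]\label{thm:2}
Let $\alpha\ge0$ and $\kappa_1,\dots,\kappa_n\in\{\pm1\}$. Let $\psi$ be a
smooth solution without collisions, on $[0,S_0]\times\R/L_0\Z$, of
\begin{equation}\label{eq:KMD}
\partial_s\psi_j=\kappa_j\alpha+i\kappa_j\partial_z^2\psi_j
+2i\sum_{l\ne j}\kappa_l\frac{\psi_j-\psi_l}{|\psi_j-\psi_l|^2}.
\end{equation}
Take as carrier a circle at rest of length $L=2\pi\varrho_\eps\in L_0\Z$, with
$L\le\Lambda^{3/4}$ and $\sqrt\Lambda/\varrho_\eps\to\alpha$, and let
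$\Gamma(s)$ be the bundle defined by $\psi$. For every well-prepared family of
data,
\[
\sup_{0\le s\le S_0}\frac1L\,\|\omega(u^s)-2\pi\delta_{\Gamma(s)}\|_\flat=o(h).
\]
\end{thm}

For $\alpha=0$, \eqref{eq:KMD} is the system of \cite{KMD} with circulations of
both signs. Theorem \ref{thm:2} thus answers the question of \cite{JSpar} on
anti-parallel filaments, with large rings in $\R^3$ taking the place of the
periodic cylinder.

The next result shows that axial symmetry hides part of the dynamics.

\begin{thm}[Persistence and instability of leapfrogging]\label{thm:3}
Let $w_0$ be a leapfrogging orbit.
\begin{enumerate}
\item[(i)] Let $\Gamma(s)$ be the corresponding pair of rings. There is $c>0$
such that, for all data with $\Sigma\le\Lambda^{-1/2}$, we have
$\|\omega(u^s)-2\pi\delta_{\Gamma(s)}\|_\flat=o(h)$ uniformly for
$0\le s\le c\log\Lambda$.
\item[(ii)] For $w_0$ in an open set of orbits, which contains orbits of
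arbitrarily small size, there is $c>0$ with the following property. For every
small $\iota>0$ there are a time $s_\iota=O(|\log\iota|)$ and a smooth solution
$w$ of \eqref{eq:two} on $[0,s_\iota]$ with $\|w(0)-w_0(0)\|_{C^2}\le\iota$,
such that for all data well prepared for $w$ and all small $\eps$,
\[
\|\omega(u^{s_\iota})-\nu\|_\flat\ge c\,h
\]
for every vector measure $\nu$ invariant under rotations about the axis.
\end{enumerate}
\end{thm}

We now give the quantitative statement. Its constants do not depend on $S_0$.

\begin{thm}\label{thm:4}
For every $K_0$ there are $\eps_0,\eta_0,C_0>0$ with the following property.
Let $\eps\le\eps_0$, consider a bundle satisfying \eqref{H} and a datum $u^0$
of finite energy, and set
\[
\mathcal E:=\Sigma+L\big(\lambda_*^2+\Lambda R_*^2\big)+\Lambda^{-5}.
\]
Then
\[
\|\omega(u^s)-2\pi\delta_{\Gamma(s)}\|_\flat
\le C_0\,h\,\big(L\,\mathcal E\,e^{C_0s}\big)^{1/2}
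\]
for every $s\in[0,S_0]$ such that $\mathcal Ee^{C_0s}\le\eta_0$.
\end{thm}

These results stop before the first collision of strands and say nothing about
reconnection. They also leave open the fate of data with an excess energy of
order one.

\section{Strategy for the proofs}\label{sec:strategy}

The proof of Theorem \ref{thm:4} is a Gronwall argument for a modulated energy,
essentially $E_\eps(u)-\frac\Lambda2\int U\cdot j$ minus its reference value,
where $U$ is a divergence-free field transporting $\Gamma$.

Several ideas come from earlier work. Comparing length with the flux of a
well-chosen field is the stability method of \cite{JSbin} for the binormal
flow. Measuring $u$ by $\nabla u-ivu$ follows Serfaty \cite{Se}. A quadratic
penalization of the displacement, by test functions with isotropic Hessian,
appears in \cite{JSpar}, and coordinates moving with a filament are used for
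the linearized equation in \cite{DJMW}. As in \cite{JSleap}, the gradient part
of $j$ is handled by the continuity equation.

The difficulty here is that the interaction of the strands is an $O(1)$ part
of an energy of size $\Lambda$, so that every term of first order in the error
must be accounted for. Two ingredients achieve this. The field $U$ is conformal
to second order in the normal planes of each strand, which gives the modulated
energy and its time derivative the same form on each normal disc. A topological
argument then shows that no strand can leave its own tube.

\medskip
\noindent{\bf Notation.} We assume \eqref{H} throughout. For $r:=c_0h$, with
$c_0=c_0(K_0)$ small, each point of $T_{4r}:=\{d<4r\}$ is uniquely of the form
$x=\gamma(\sigma)+y$ with $y\perp\tau(\sigma)$ and $|y|=d$. We set
\[
m_0:=|\partial_\sigma\gamma|=1+O(h),\qquad m:=m_0(1-k\cdot y),
\]
so that $dx=m\,d\sigma\,dy$ and $\nabla\sigma=\tau/m$. Vector fields are split
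as $\Phi=\Phi_\sigma\nabla\sigma+\Phi_\perp$, with $\Phi_\perp\perp\tau$. The
normal disc of radius $r$ at $\sigma$, called a \emph{slice}, is identified
with $B_r\subset\R^2$, and $\nabla^\perp:=\tau\times\nabla_y$.

Two parameters, $\eta$ small and $K$ large, are fixed in Proposition
\ref{prop:coer} in terms of $K_0$. The symbols $\bar C$ and $\bar O$ refer to
constants depending only on $K_0$, while $C$ and $O$ may also depend on $\eta$
and $K$. We take $\eps$ small in terms of all three. A quantity is \emph{tame}
if it is bounded by a fixed power of $\Lambda$. It is \emph{negligible} if it is
$O(\Lambda^{-8})$, and $\approx$ denotes equality up to negligible terms. We
only consider maps with $E_\eps(u)\le\Lambda^2$. For these, the integral of
$1-|u|^2$ against a function of tame $L^2$ norm is negligible.

\subsection{A flow adapted to the strands}

Given a field $U$, let $\St$ be the symmetric part of $\nabla U$ and set
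\[
\D:=\partial_s+U\cdot\nabla,\qquad \Lie\Phi:=\D\Phi+\sum_l\Phi_l\nabla U_l .
\]
Thus $\Lie$ is the Lie derivative of one-forms, and $\Lie\nabla f=\nabla\D f$.

\begin{prop}\label{prop:flow}
There is a compactly supported field $A_U$ with tame derivatives such that
$U:=\curl A_U$ satisfies
\[
|A_U|\le\eta,\qquad|\partial_sA_U|+|\nabla A_U|+|\nabla U|\le C .
\]
In $T_{2r}$ the derivatives of $U$ of order at most $6$ are bounded by $C$, and
\begin{gather}
U=\partial_s\gamma-(y\cdot\partial_s\tau)\tau+K\tau\times y
-\tfrac\lambda2y+O(d^2),\label{eq:U}\\
\D\sigma=0,\qquad \D m=m\big(\lambda+\ell\cdot y+O(d^2)\big),\qquad
\D\log d=-\tfrac\lambda2-\tfrac14\ell\cdot y+O(d^2),\label{eq:Dm}\\
\St_{\tau\tau}=\frac{\D m}m,\qquad\St_{\tau\perp}=O(d),\qquad
\St_{\perp\perp}=-\frac{\D m}{2m}\,{\rm Id}+O(d^2),\label{eq:S}
\end{gather}
for a bounded normal vector $\ell(s,\sigma)$. Moreover
$\Lie(\tau\times y/d^2)=O(1)$ there.
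\end{prop}

We denote by $\mu(s,\sigma,y)$ the affine function of $y$ such that
$\D m=\mu+O(d^2)$, and by $\mu_0=\partial_sm_0$ its value at $y=0$.

Next we truncate the Biot--Savart field. Let $\delta:=\Lambda^{-20}$ and
$\delta_0:=\delta m_0^{-1/2}$; the factor $m_0^{-1/2}$ makes the truncation
follow the flow. Fix a smooth function $l_1(t)$, constant for $t\le\frac12$ and
equal to $\log t$ for $t\ge1$, and set
\[
l:=\log\delta_0+l_1(d/\delta_0),\qquad
c_\delta(s,\sigma):=-\frac12\int l\,\Delta_yl\,dy=-\pi\log\delta_0+{\rm const}.
\]
Let $\bar\A$ be equal to $-\ba\,l+\A^\reg$ in $T_r$ and to $\A$ elsewhere, and
define
\[
\bar v:=\curl\bar\A,\qquad A:=\bar\A-\tfrac\Lambda2A_U,\qquad B:=\Lie A,\qquad
a_0:=\big(\A^\reg-\tfrac\Lambda2A_U\big)(\gamma)\cdot\partial_\sigma\gamma .
\]

\begin{prop}\label{prop:fields}
(a) In $T_r$ we have $\bar v=\nabla^\perp l+\bar O(\sqrt\Lambda)$ and
$\curl\bar v=\Delta_yl\;\tau+\bar O(1/\delta)$. The field $\curl\bar v$
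vanishes for $d\ge\delta_0$, and
\begin{equation}\label{eq:vbar}
\frac12\int|\bar v|^2\approx\int_\T m_0c_\delta\,d\sigma
+\pi\int_\Gamma\A^\reg\cdot\tau .
\end{equation}
(b) There is a function $\bar p$, with $\|\bar p\|_{L^2}$ and
$\|\partial_s\bar p\|_{L^2}$ tame, such that $\Lie\bar v-\nabla\bar p$ is
supported in $T_{4\delta}$ and is $O(\sqrt\Lambda)$.

\noindent(c) There are fields $A'$ and $B'$ with tame Lipschitz norms, which
differ from $A$ and $B$ by gradients of compactly supported functions, such
that $|A'|\le\bar C\eta\Lambda$ and $|B'|\le C\Lambda$ in $\R^3$. In $T_r$ they
satisfy $|A'_\perp|\le\bar C\Lambda d$, $|B'_\perp|\le C\Lambda d$, and
\begin{align}
A'_\sigma&=-\frac{m_0+m}2\,l+a_0+\frac{\Lambda_*}2(m_0-m)
+\frac K4\Lambda m_0d^2+\bar O(\Lambda d^2+\Lambda R_*d),\label{eq:A}\\
B'_\sigma&=-\frac{\mu_0+\mu}2\,l+\partial_sa_0+\frac{\Lambda_*}2(\mu_0-\mu)
+\frac{\mu_0+\mu}4+O(\Lambda d^2+\Lambda R_*d+\delta).\label{eq:B}
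\end{align}
\end{prop}

The other strands enter these expansions only through $a_0$ and the remainders.
This is where both the motion law and the scale $h$ are used.

\subsection{Slices and excess energy}

In this subsection and the next two, time is fixed and $u$ is any map with
$E_\eps(u)\le\Lambda^2$. We write $Du:=\nabla u-i\bar vu$, with components
$D_\tau u$ and $D_\perp u$ in $T_r$. Let $e(\sigma)$ be the planar
Ginzburg--Landau energy of $u$ on the slice at $\sigma$, and let
$J_\sigma:=\frac12\omega\cdot\tau$ be its planar Jacobian. There are three
kinds of slices.
\begin{itemize}
\item A slice is \emph{heavy}, $\sigma\in\mathcal H$, if
$e(\sigma)>\frac98\pi\Lambda$.
\item It is \emph{regular}, $\sigma\in\G$, if it is not heavy and
$\|J_\sigma-\pi\delta_\xi\|_{\dot W^{-1,1}(B_r)}<\eps^{1/4}$ for some
$\xi\in B_{r/4}$. We fix a measurable choice $\xi=\xi(\sigma)$.
\item Otherwise it is \emph{deficient}, $\sigma\in\mathcal B$.
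\end{itemize}
By Theorem \ref{thm:balls}, on a deficient slice $J_\sigma$ is within
$\eps^{1/4}$ of $0$, of some $-\pi\delta_a$, or of some $\pi\delta_a$ with
$|a|\ge r/4$.

On a regular slice we move the reference vortex to $\xi$. Let
$\delta':=\Lambda^{-40}$, let $B_\xi:=B(\xi,\delta')$ be the core, and set
\[
l_\xi:=\log\max(|y-\xi|,\delta'),\qquad g:=l_\xi-l,\qquad
D^\xi u:=D_\perp u-iu\nabla^\perp g .
\]
The potential energy of the core, the excess of the core and the excess of the
slice are
\begin{gather*}
P:=\int_{B_\xi}\frac{(1-|u|^2)^2}{4\eps^2},\qquad
X_{\rm in}:=\frac12\int_{B_\xi}|\nabla_yu|^2+P-\pi\log\frac{\delta'}\eps-c_*
+\Lambda^{-10},\\
X:=X_{\rm in}+\int_{B_r\setminus B_\xi}\frac{|D^\xi u|^2}2
+\frac{(1-|u|^2)^2}{4\eps^2}.
\end{gather*}

\begin{prop}\label{prop:slice}
On a regular slice, $X_{\rm in}\ge0$ and
$|P-\frac\pi2|\le\bar C(\sqrt X+X)$. For every affine function $\nu$ with
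$|\nu(0)|+|\nabla\nu|\le1$,
\begin{multline}\label{eq:slice}
\frac12\int_{B_r}\nu|D_\perp u|^2\approx
\nu(\xi)\big(\pi\Lambda_*+X_{\rm in}-P\big)
+\frac12\int_{B_r\setminus B_\xi}\nu|D^\xi u|^2\\
+\pi\big(\nu(0)+\nu(\xi)\big)l(\xi)+\nu(0)c_\delta
+\bar O\big(\Lambda|\xi|^2+|\xi|\sqrt{\Lambda X}\big).
\end{multline}
\end{prop}

The total distance from $u$ to the reference configuration is measured by
\[
\N:=\int_{\R^3\setminus T_r}|Du|^2+\int_{T_r}|D_\tau u|^2
+\int_\G\big(X+\Lambda|\xi|^2\big)d\sigma+\int_{\mathcal H}e\,d\sigma
+\Lambda|\mathcal B|+\Lambda^{-5}.
\]
Negligible terms are $o(\N/\Lambda)$, even after integration over $\T$.

\begin{prop}\label{prop:vort}
(a) We have
$\int_{T_r}d^2|D_\perp u|^2\le\bar C\Lambda\int_\G|\xi|^2+\bar Cr^2\N$ and
$\int_{\{d\ge r/2\}}|Du|^2\le\bar C\N$.

\noindent(b) Let $\Phi$ be a field of tame Lipschitz norm, with $|\Phi|\le M_0$
in $\R^3$ and $|\Phi_\perp|\le M_1d$ in $T_r$, where
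$1\le M_0,M_1\le\Lambda^2$. Then
\[
\Big|\int\Phi\cdot\omega-2\pi\int_\G\Phi_\sigma(\xi)\,d\sigma\Big|
\le\frac{\bar C}\Lambda\Big[(M_0+\eta M_1)\N
+\frac{M_1}\eta\,\Lambda\int_\G|\xi|^2\Big].
\]
\end{prop}

\subsection{Coercivity of the modulated energy}

Set $c(s,\sigma):=\pi\Lambda_*m_0+m_0c_\delta+2\pi a_0$ and
\[
\F:=E_\eps(u)-\frac\Lambda2\int U\cdot j+\frac12\int|\bar v|^2
-\int_\T c\,d\sigma+\frac\Lambda2\int\bar p\,(|u|^2-1).
\]
The last term is negligible, but its time derivative will not be. By
\eqref{eq:vbar},
\begin{equation}\label{eq:F1}
\F\approx E_\eps(u)-H_\eps(\Gamma)
-\tfrac\Lambda2\langle\omega-2\pi\delta_\Gamma,A_U\rangle .
\end{equation}
On the other hand, expanding $|Du|^2$ and using $\bar v-\frac\Lambda2U=\curl A'$,
\begin{equation}\label{eq:F2}
\F\approx\int\Big(\frac{|Du|^2}2+\frac{(1-|u|^2)^2}{4\eps^2}\Big)
+\int A'\cdot\omega-\int_\T c\,d\sigma .
\end{equation}
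The integrations by parts are legitimate, since $j\in L^2+L^1$ and
$A=O(|x|^{-2})$ at infinity. We write
\[
\F^*:=\max(\F,0)+L\Lambda R_*^2+\Lambda^{-5}.
\]

\begin{prop}\label{prop:coer}
One can fix $\eta$ and $K$, depending only on $K_0$, so that
$\N\le C(\F^*+\Lambda|\mathcal B|)$.
\end{prop}

\subsection{The strands stay in their tubes}

A slice that has lost its vortex has an energy deficit of order $\Lambda$, which
explains the term $\Lambda|\mathcal B|$. To remove it we use that vortex lines
cannot end. Fix a cut-off $0\le\chi_1(y)\le1$, equal to $1$ on $B_{r/32}$,
supported in $B_{r/16}$ and with $|\nabla\chi_1|\le\bar C/r$, and define the
flux defect
\[
\fd:=\int_\T\Big|\int_{B_r}\chi_1J_\sigma\,dy-\pi\Big|\,d\sigma .
\]

\begin{prop}\label{prop:key}
There is $\eta_1=\eta_1(K_0)>0$ such that if
\begin{equation}\label{eq:boot}
\fd\le\eta_1r\qquad\text{and}\qquad\F^*\le\eta_1,
\end{equation}
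then $\N\le C\F^*$ and $\fd\le C\F^*/\Lambda$.
\end{prop}

The bound on $\fd$ in the conclusion is much better than the one assumed. This
allows a continuity argument in time.

\subsection{Time evolution of the modulated energy}

For smooth, compactly supported, divergence-free $V$, solutions of (GP) satisfy
\begin{equation}\label{eq:cons}
\frac d{ds}\int V\cdot j=\int\partial_sV\cdot j
+\frac2\Lambda\int\partial_kV_l\,(\partial_ku,\partial_lu),
\qquad\partial_s|u|^2=-\frac2\Lambda\dv j .
\end{equation}
These identities hold in the energy space by persistence of regularity and
continuity of the flow \cite{Ge}.

\begin{prop}\label{prop:dF}
Along a solution of {\rm(GP)} with $E_\eps(u)\le\Lambda^2$,
\[
\Big|\frac{d\F}{ds}\Big|\le C\big(\N+L\lambda_*^2+L\Lambda R_*^2\big).
\]
\end{prop}

\section{Proofs}

We shall repeatedly use a radial gauge. For a field $W$ near $\Gamma$, define
$\mathcal IW$ by
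\begin{equation}\label{eq:I}
(\mathcal IW)_\sigma:=\int_0^1m(ty)\det\big(\tau,W(\gamma+ty),y\big)\,dt,\qquad
(\mathcal IW)_\perp:=\Big(\int_0^1t\,W(\gamma+ty)\cdot\tau\,dt\Big)\tau\times y .
\end{equation}
Cartan's homotopy formula for the dilations $\gamma+y\mapsto\gamma+ty$ shows
that $\curl\mathcal IW=W$ if $\dv W=0$, and that for every field $\Phi$
\begin{equation}\label{eq:gauge}
\Phi-\nabla f_\Phi=\big(\Phi(\gamma)\cdot\partial_\sigma\gamma\big)\nabla\sigma
+\mathcal I\curl\Phi,\qquad f_\Phi:=\int_0^1\Phi(\gamma+ty)\cdot y\,dt .
\end{equation}
Let $\chi$ be a cut-off equal to $1$ in $T_r$ and supported in $T_{2r}$. By
\eqref{eq:gauge},
\begin{equation}\label{eq:gauge2}
|\nabla(\chi f_\Phi)|\le\bar C\sup_{T_{2r}}\big(|\Phi|+r|\curl\Phi|\big).
\end{equation}

\pf{Proposition \ref{prop:flow}}

\step{1: the field near a strand} Consider
$U=\partial_s\gamma-(y\cdot\partial_s\tau)\tau+Y$, where $Y$ is normal and
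vanishes on $\Gamma$. For fixed $\sigma$, the relation
$(x-\gamma(s,\sigma))\cdot\tau(s,\sigma)=0$ is preserved along the trajectories
of $U$. Hence $\D\sigma=0$ and $\D\log d=Y\cdot y/d^2$. From $\Lie\nabla\sigma=0$
and $\nabla\sigma=\tau/m$ we get $\St_{\tau\tau}=\D m/m$. The block
$\St_{\perp\perp}$ is the symmetric part of $\nabla_yY$. On $\Gamma$ we have
$(\tau\cdot\nabla)U=\lambda\tau+\partial_s\tau$, and
$\tau\cdot(e\cdot\nabla)U=-e\cdot\partial_s\tau$ for normal $e$. Thus
$\St_{\tau\perp}=0$ on $\Gamma$.

Let $Y_1:=K\tau\times y-\frac\lambda2y$. If $Y=Y_1+O(d^2)$, then
$\D m/m=\lambda+\ell\cdot y+O(d^2)$ for a vector $\ell$ that does not depend on
the $O(d^2)$ terms. Set
\[
Y_2:=-\tfrac12(\ell\cdot y)y+\tfrac14d^2\ell .
\]
For $Y=Y_1+Y_2$ we have $\St_{\perp\perp}=-\frac12(\lambda+\ell\cdot y){\rm Id}$,
so that $F:=m\dv U=O(d^2)$. Adding to $Y$ the field
\[
Y_3:=-\frac ym\int_0^1tF(\gamma+ty)\,dt=O(d^3)
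\]
changes $m\dv U$ by $\dv_y(mY_3)=-F$. The resulting field $U^{\rm loc}$ is
divergence free and satisfies \eqref{eq:U}--\eqref{eq:S}.

If $\theta$ is the polar angle in a local normal frame $(e_1,e_2)$, then
$\tau\times y/d^2=\nabla\theta+(\partial_\sigma e_1\cdot e_2)\nabla\sigma$. The
function
$\D\theta=K+\frac14(\tau\times y)\cdot\ell-\partial_se_1\cdot e_2$ is smooth.
This gives the last assertion.

\step{2: gluing} Apply Step 1 to the carrier, with $K=0$, in a tube of fixed
radius. The potential \eqref{eq:I} of the resulting field vanishes on the
carrier. Cutting it off at a distance $\eta/\bar C$, we obtain a field $A^1$
with bounded derivatives, such that $|A^1|\le\eta/2$ and
$\curl A^1=\partial_s\gamma_0$ on the carrier. By \eqref{eq:bundle},
$U^{\rm loc}-\curl A^1=O(h)$ on $\Gamma$. Therefore
$A^2:=\mathcal I(U^{\rm loc}-\curl A^1)$ has bounded derivatives, and
$|A^2|\le Cr^2$, $|\nabla A^2|\le Cr$ in $T_{3r}$. We take
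$A_U:=A^1+\tilde\chi A^2$, where $\tilde\chi$ is a cut-off at scale $r$, equal
to $1$ in $T_{2r}$ and supported in $T_{3r}$. \qed

\pf{Proposition \ref{prop:fields}} We use Lemma \ref{lem:A} throughout.

\step{1: proof of (a)} Let $\zeta:=(t\,l_1'(t))|_{t=d/\delta_0}$. Then
$\nabla l=\zeta y/d^2+(1-\zeta)\nabla\log\delta_0$, and
\[
\bar v=\zeta\,\frac{\tau\times y}{d^2}+v',\qquad
v':=-\zeta\,\frac{y\times(\ba-\tau)}{d^2}
-(1-\zeta)\nabla\log\delta_0\times\ba-l\curl\ba+v^\reg .
\]
The first term of $\bar v$ is $\nabla^\perp l$. Since $\ba=\tau$ on $\Gamma$,
we have $|v'|\le\bar C\sqrt\Lambda$ and $|\nabla v'|\le\bar C/\delta$. The
field $\tau\times y/d^2$ is curl free off $\Gamma$, and $\bar v=v$ for
$d\ge\delta_0$. This proves the statements on $\bar v$ and $\curl\bar v$. For
\eqref{eq:vbar}, write $\int|\bar v|^2=\int\bar\A\cdot\curl\bar v$. Then use
$\int\Delta_yl\,dy=2\pi$ and
$\bar\A\cdot\tau=-l+\A^\reg(\gamma)\cdot\tau+O(\delta\sqrt\Lambda)$ for
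$d\le\delta_0$.

\step{2: proof of (b)} Since $\D\log\delta_0=-\lambda/2$, \eqref{eq:Dm} gives
\begin{equation}\label{eq:Dl}
\D\zeta=O(d),\qquad
\D l=-\tfrac\lambda2-\tfrac14\ell\cdot y+O(d^2+\delta).
\end{equation}
As $U$ transports $\Gamma$, the operators $\D$ and $\Lie$ preserve the order of
vanishing on $\Gamma$ of smooth functions and fields. Hence
$\Lie v'=O(\sqrt\Lambda)$ and, by the last assertion of Proposition
\ref{prop:flow}, $\Lie\bar v=O(\sqrt\Lambda)$ in $T_r$.

For $d\ge\delta_0$ we have $\Lie\bar v=\nabla p$, where $p:=\D\Theta$ is single
valued. Both $p$ and $\partial_sp$ decay like $|x|^{-2}$, with tame constants.
Let $p_0(s,\sigma)$ be the mean of $p$ over the circle $d=3\delta$. Then
$|\nabla p_0|\le C\sqrt\Lambda$, and $|p-p_0|\le C\delta\sqrt\Lambda$ for
$2\delta\le d\le4\delta$. We define $\bar p$ by interpolating, with a cut-off
in that region, between $p_0$ inside and $p$ outside.

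\step{3: expansion of $A$} In $T_{2r}$ write $A=-\ba\,l+A^\reg$ with
$A^\reg:=\A^\reg-\frac\Lambda2A_U$, and let
$W:=\curl A^\reg=v^\reg-\frac\Lambda2U$. Set $A':=A-\nabla(\chi f_{A^\reg})$.
The bound $|A'|\le\bar C\eta\Lambda$ follows from \eqref{eq:gauge2}. In $T_r$,
\[
A'=-\ba\,l+a_0\nabla\sigma+\mathcal IW .
\]
By \eqref{eq:U} and the bound $|\nabla v^\reg|\le\bar C\Lambda$,
\[
W=W(\gamma)-\tfrac\Lambda2K\,\tau\times y+\bar O(\Lambda d),\qquad
|W(\gamma)|\le\bar C\Lambda .
\]
Thus $|(\mathcal IW)_\perp|\le\bar C\Lambda d$ and
\[
(\mathcal IW)_\sigma=\Psi+\tfrac K4\Lambda m_0d^2+\bar O(\Lambda d^2),\qquad
\Psi:=\det\big(\partial_\sigma\gamma,W(\gamma),y\big).
\]
By \eqref{eq:R}, the normal part of $W(\gamma)$ is
$-\frac{\Lambda_*}2\tau\times k-\frac\Lambda2R$. Hence
\begin{equation}\label{eq:Psi}
\Psi=\tfrac{\Lambda_*}2(m_0-m)-\tfrac\Lambda2\det(\partial_\sigma\gamma,R,y).
\end{equation}
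Together with $\ba=\frac{m_0+m}2\nabla\sigma+\bar O(d^2)$, this gives
\eqref{eq:A} and the bound on $A'_\perp$.

\step{4: expansion of $B$} Let $B^\reg:=\Lie A^\reg$ and
$B':=B-\nabla(\chi f_{B^\reg})$. Since $U$ and $W$ are divergence free,
\[
W':=\curl B^\reg=\D W-(W\cdot\nabla)U .
\]
The contribution of $A_U$ to $W'$ is $-\frac\Lambda2\partial_sU$. Lemma
\ref{lem:A} then gives $|B^\reg|+|W'|+|\nabla W'|\le C\Lambda$ in $T_{2r}$.
By \eqref{eq:gauge2} and the bounds outside $T_r$, we get $|B'|\le C\Lambda$
everywhere. Since $U$ transports $\gamma$, we have
$B^\reg(\gamma)\cdot\partial_\sigma\gamma=\partial_sa_0$. So in $T_r$
\[
B'=-(\D l)\,\ba-l\,\Lie\ba+(\partial_sa_0)\nabla\sigma+\mathcal IW'.
\]
Here $\Lie\ba=\frac{\mu_0+\mu}2\nabla\sigma+O(d^2)$. We have
$\mu=m_0(\lambda+\ell\cdot y-\lambda k\cdot y)$, so \eqref{eq:Dl} gives
\[
-\frac{m_0+m}2\,\D l=\frac{\mu_0+\mu}4+O(d^2+\delta).
\]
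Next, $|(\mathcal IW')_\perp|\le C\Lambda d$ and
$(\mathcal IW')_\sigma=\det(\partial_\sigma\gamma,W'(\gamma),y)+O(\Lambda d^2)$.
To compute this determinant, let $M$ be the traceless matrix
$\zeta'\mapsto(\zeta'\cdot\nabla)U(\gamma)$. Then
\[
\partial_s\partial_\sigma\gamma=M\partial_\sigma\gamma,\qquad
\D y=My+O(d^2),\qquad \tfrac d{ds}W(\gamma)=MW(\gamma)+W'(\gamma).
\]
Therefore $\det(\partial_\sigma\gamma,W'(\gamma),y)=\D\Psi+O(\Lambda d^2)$. By
\eqref{eq:Psi}, this is
$\frac{\Lambda_*}2(\mu_0-\mu)+O(\Lambda d^2+\Lambda R_*d)$, and \eqref{eq:B}
follows. \qed

\pf{Proposition \ref{prop:slice}}

\step{1: the core} Apply Theorem \ref{thm:lower} in $B_\xi$, with
$\eps/\sqrt{1+t}$ in place of $\eps$ and $|t|\le\frac12$. The error term is
smaller than $\Lambda^{-10}$, so
\[
X_{\rm in}+tP\ge\tfrac\pi2\log(1+t).
\]
Taking $t=0$ gives $X_{\rm in}\ge0$. Taking $t=\pm\min(\sqrt X,\frac12)$ gives
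the estimate on $P$. In $B_\xi$ we have
$D^\xi u=\nabla_yu-i(\bar v_\perp-\nabla^\perp l)u$, and
$|\bar v_\perp-\nabla^\perp l|\le\bar C\sqrt\Lambda$. Hence
\begin{equation}\label{eq:core}
\frac12\int_{B_\xi}\nu|D^\xi u|^2+\pi\nu(\xi)\log\frac1{\delta'}
\approx\nu(\xi)\big(\pi\Lambda_*+X_{\rm in}-P\big).
\end{equation}
With $q:=(iu,D^\xi u)$ we have the pointwise identity
\begin{equation}\label{eq:decomp}
\tfrac12|D_\perp u|^2=\tfrac12|D^\xi u|^2+\nabla^\perp g\cdot q
+\tfrac12|u|^2|\nabla g|^2 .
\end{equation}
On a regular slice $\|1-|u|^2\|_{L^2}\le\bar C\eps\sqrt\Lambda$. We may thus
replace $|u|^2$ by $1$ when it multiplies a tame function.

\step{2: the cross term} Let $\chi_0(y)$ be a cut-off at scale $r$, equal to
$1$ on $B_{r/2}$ and supported in $B_r$, and let $\psi:=\chi_0\nu g$. Then
\[
\int\nabla^\perp\psi\cdot q\approx
-\int\psi\,(2J_\sigma-\Delta l_\xi)
+\int\psi\,(\curl\bar v\cdot\tau-\Delta l).
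\]
The measure $\Delta l_\xi$ is uniform on $\partial B_\xi$ and has mass $2\pi$.
The function $\psi$ has a tame Lipschitz norm and oscillates by at most
$\bar C\delta'/\delta$ on $B_\xi$. So the first integral is negligible. The
second is $O(\delta\log\Lambda)$ by Proposition \ref{prop:fields}(a).

It remains to integrate $q$ against
\[
\nu\nabla^\perp g-\nabla^\perp\psi
=\nabla^\perp\big((1-\chi_0)\nu g\big)-g\nabla^\perp\nu .
\]
For $|y|\ge r/2$ we have $|g|+r|\nabla g|\le\bar C|\xi|/r$. Comparing $l_\xi$
with its translate centred at $0$ gives
$\|g\|_{L^2(B_r)}\le\bar C(|\xi|\sqrt{\log\Lambda}+\delta)$. The field above
therefore has $L^2$ norm at most $\bar C(\sqrt\Lambda|\xi|+\delta)$. It is
$O(\log\Lambda)$ on $B_\xi$, whose contribution is negligible. By the
Cauchy--Schwarz inequality outside $B_\xi$,
\[
\int\nu\nabla^\perp g\cdot q\approx\bar O\big(|\xi|\sqrt{\Lambda X}\big).
\]

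\step{3: the last term} Since $\nu$ is affine,
\[
\nu|\nabla g|^2=\dv\big(\nu g\nabla g-\tfrac12g^2\nabla\nu\big)-\nu g\Delta g .
\]
The boundary terms on $\partial B_r$ are $\bar O(|\xi|^2/r^2)$. The functions
$l$ and $l_\xi$ are the logarithmic potentials of their Laplacians, so
$\int l_\xi\Delta l=\int l\Delta l_\xi\approx2\pi l(\xi)$. Consequently
\[
-\int\nu g\Delta l_\xi\approx2\pi\nu(\xi)\big(l(\xi)-\log\delta'\big),\qquad
\int\nu g\Delta l\approx\nu(0)\big(2\pi l(\xi)+2c_\delta\big),
\]
and
\[
\frac12\int_{B_r}\nu|\nabla g|^2\approx\pi\nu(\xi)\log\frac1{\delta'}
+\pi\big(\nu(0)+\nu(\xi)\big)l(\xi)+\nu(0)c_\delta+\bar O(\Lambda|\xi|^2).
\]
Inserting this, Step 2 and \eqref{eq:core} in \eqref{eq:decomp} gives
\eqref{eq:slice}. \qed

\pf{Proposition \ref{prop:vort}}

\step{1: proof of (a)} On a regular slice we have
$|\nabla g|\le\bar C|\xi|/|y|^2$ for $|y|\ge2|\xi|+2\delta_0$. Moreover
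$\int_{B_r}|\nabla g|^2\le\bar C\log\Lambda$ and
$\int_{B_\xi}|D^\xi u|^2\le\bar C\Lambda$. Up to negligible terms, it follows
that
\begin{equation}\label{eq:ann}
\int_{B_r}d^2|D_\perp u|^2\le\bar C(r^2X+\Lambda|\xi|^2),\qquad
\int_{B_r\setminus B_\rho}|D_\perp u|^2\le\bar C(X+\Lambda|\xi|^2)
\quad\text{if }\rho\ge\max(2|\xi|,\tfrac r8).
\end{equation}
On every slice $\int_{B_r}|\bar v|^2\le\bar C\log\Lambda$, and
$|u|^2\le2+(1-|u|^2)^2$. Hence
\begin{equation}\label{eq:crude}
\int_{B_r}|D_\perp u|^2\le\bar C(e+\log\Lambda).
\end{equation}
We use \eqref{eq:ann} on $\G$ and \eqref{eq:crude} elsewhere, and integrate in
$\sigma$.

\step{2: proof of (b)} With $\chi_0$ as above, write
\[
\Phi=(1-\chi_0)\Phi+\chi_0\Phi_\perp+\chi_0\Phi_\sigma\nabla\sigma .
\]
Each Cartesian component of the first term is a product $\be\times\be'$ with
$|\be|,|\be'|\le\sqrt{M_0}$, and vanishes for $d\le r/2$. By Lemma
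\ref{lem:prod} and (a), this term contributes at most $\bar CM_0\N/\Lambda$.

The second term is $\be\times\be'$, where $\be=(\eta M_1)^{1/2}\tau$, cut off
outside $T_{2r}$, and $\be'=(\eta M_1)^{-1/2}\chi_0\Phi\times\tau$. Up to a
negligible error it contributes at most
\[
\frac{\bar CM_1}\Lambda\int_{T_r}\big(\eta|D_\tau u|^2
+\eta^{-1}d^2|D_\perp u|^2\big),
\]
to which we apply (a).

The third term contributes $2\int_\T\int_{B_r}\chi_0\Phi_\sigma J_\sigma\,dy\,d\sigma$.
On $\G$ the inner integral is $\approx\pi\Phi_\sigma(\xi)$. On the other slices
it is at most $\bar CM_0(e+\Lambda)/\Lambda$, by \eqref{eq:JS}. \qed

\pf{Proposition \ref{prop:coer}} Define
\[
Q(\sigma):=\int_{B_r}m\Big(\frac{|D_\perp u|^2}2
+\frac{(1-|u|^2)^2}{4\eps^2}\Big)dy-c+2\pi A'_\sigma(\xi)\mathbf 1_\G .
\]
By \eqref{eq:F2}, Proposition \ref{prop:fields}(c) and Proposition
\ref{prop:vort}(b),
\[
\F\ge\frac12\int_{\R^3\setminus T_r}|Du|^2+\frac12\int_{T_r}|D_\tau u|^2
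+\int_\T Q\,d\sigma-\bar C\eta\N-\frac{\bar C}\eta\Lambda\int_\G|\xi|^2 .
\]
On a regular slice we use \eqref{eq:slice} with $\nu=m$, and \eqref{eq:A}. The
terms containing $l(\xi)$, $\Lambda_*$, $c_\delta$, $a_0$ and $P$ cancel. Up to
a negligible term, what remains is
\[
Q\ge\tfrac12X+(K-\bar C)\Lambda|\xi|^2-\bar C\Lambda R_*^2 .
\]
For every $\sigma$ we have $|c-\pi\Lambda|\le\bar C\eta\Lambda$. On a heavy
slice the integral in $Q$ is at least $(1-o(1))e$, because
$\int_{B_r}|\bar v|^2=o(\Lambda)$. So $Q\ge e/10$ there, if $\eta$ is small. On
a deficient slice $Q\ge-4\Lambda$. Summing up,
\[
\F\ge\Big(\frac1{10}-\bar C\eta\Big)\N
+\Big(K-\frac{\bar C}\eta\Big)\Lambda\int_\G|\xi|^2
-5\Lambda|\mathcal B|-\bar CL\Lambda R_*^2-\Lambda^{-5}.
\]
We choose $\eta$ small, and then $K$ large. \qed

\pf{Proposition \ref{prop:key}} Call a slice \emph{$\rho$-centred} if it is
regular and $|\xi|<\rho$.

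\step{1: a torus that no vortex crosses} We claim that there is $c_1>0$ with
the following property. Let $\rho\in[\frac r{32},\frac r4]$ and
$\vartheta\in[r,1]$. Suppose that
\begin{equation}\label{eq:torus}
\int_{\{\rho/2<d<\rho\}}\big(\vartheta|D_\tau u|^2
+\vartheta^{-1}\rho^2|D_\perp u|^2\big)\le c_1\Lambda\rho^2,
\end{equation}
and that at least half of each circle of $\T$ consists of $\rho/2$-centred
slices. Then the slices that are neither heavy nor $\rho$-centred have total
measure at most $C\eps^{1/5}$.

We argue on one circle of $\T$. Choose a periodic normal frame with bounded
twist, let $\theta$ be the polar angle, and set $\tilde u:=ue^{-i\Theta}$. In
the coordinates $(\sigma,d,\theta)$, on the region of \eqref{eq:torus},
\[
|\partial_\theta\tilde u|\le\rho|D_\perp u|,\qquad
|\partial_\sigma\tilde u|\le\bar C(|D_\tau u|+\rho|D_\perp u|).
\]
Hence there is a set $I\subset(\rho/2,\rho)$ with $|I|\ge\rho/4$ such that, for
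$t\in I$, on the torus $\{d=t\}$,
\[
\iint\Big(\vartheta|\partial_\sigma\tilde u|^2
+\vartheta^{-1}|\partial_\theta\tilde u|^2
+\frac{(1-|u|^2)^2}{\vartheta\,\eps}\Big)d\sigma\,d\theta\le\bar Cc_1\Lambda .
\]
In the variables $(\sigma/\vartheta,\theta)$, the left-hand side dominates the
planar energy with parameter $\sqrt\eps$. If $c_1$ is small, that energy is at
most $\pi\Lambda/4$ on a rectangle made of four periods. We apply Theorem
\ref{thm:novortex} on this rectangle, with a cut-off whose periodic translates
add up to $1$. For every $\varphi(\sigma)$ with $|\varphi'|\le1$ we obtain
\[
\Big|\int\varphi'(\sigma)F_t(\sigma)\,d\sigma\Big|\le\eps^{1/5},\qquad
F_t(\sigma):=\int_0^{2\pi}(i\tilde u,\partial_\theta\tilde u)\,d\theta
=\oint_{|y|=t}(j-|u|^2v).
\]
So $F_t$ is within $C\eps^{1/5}$ of a constant in $L^1$. We now average over
$t\in I$. Let $\chi_I(y):=|I\cap(|y|,\infty)|/|I|$. Since $\oint v=2\pi$,
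Stokes' formula shows that $F(\sigma):=\int\chi_IJ_\sigma\,dy$ is also within
$C\eps^{1/5}$ of a constant in $L^1$.

The function $\chi_I$ is $4/\rho$-Lipschitz, equals $1$ on $B_{\rho/2}$ and
vanishes outside $B_\rho$. Thus $F=\pi+o(1)$ on $\rho/2$-centred slices, and
the constant is $\pi+o(1)$. On a slice that is neither heavy nor
$\rho$-centred, $F\le o(1)$. The claim follows.

\step{2: removing the deficient slices} On a slice that is neither heavy nor
$r/16$-centred, $\int\chi_1J_\sigma\le o(1)$. These slices therefore have
measure at most $\fd\le\eta_1r$, and they include $\mathcal B$. Proposition
\ref{prop:coer} gives $\N\le C\eta_1\Lambda r$, and so $|\mathcal H|\le C\eta_1r$.
Use \eqref{eq:ann} on the $r/16$-centred slices and \eqref{eq:crude} on the
others. This gives
\[
\int_{\{r/8<d<r/4\}}|Du|^2\le C(\N+\Lambda\fd)\le C\eta_1\Lambda r .
\]
If $\eta_1$ is small, Step 1 applies with $\rho=r/4$ and $\vartheta=r$. Hence
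$|\mathcal B|\le C\eps^{1/5}$, and Proposition \ref{prop:coer} now yields
$\N\le C\F^*$.

\step{3: improving the flux defect} Take $\rho=r/32$ and $\vartheta=1$. By
Proposition \ref{prop:vort}(a), the left-hand side of \eqref{eq:torus} is at
most $C\N\le C\eta_1$, while $\Lambda\rho^2$ is a positive constant. By the
definition of $\N$, the slices that are not $\rho/2$-centred have measure at
most $C\N$. So Step 1 applies again, if $\eta_1$ is small. Apart from a set of
measure $C\eps^{1/5}$, on which the integrand of $\fd$ is bounded, each slice
is heavy or $r/32$-centred. On centred slices the integrand is negligible. On
heavy ones it is at most $Ce/\Lambda$, by \eqref{eq:JS}. Thus
$\fd\le C\N/\Lambda$. \qed

\pf{Proposition \ref{prop:dF}}

\step{1: an exact identity} Let $Z:=\Lie\bar v$. Since $U$ and $\bar v$ are
divergence free,
\[
\curl B=Z-2\St\bar v-\tfrac\Lambda2\partial_sU,\qquad
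\frac d{ds}\,\frac12\int|\bar v|^2=\int\bar v\cdot Z-\int\St\bar v\cdot\bar v,
\qquad\int\bar v\cdot\nabla\bar p=0 .
\]
Also
\[
\St_{kl}(\partial_ku,\partial_lu)=\St_{kl}(D_ku,D_lu)+2\St\bar v\cdot j
-|u|^2\St\bar v\cdot\bar v .
\]
Conservation of energy and \eqref{eq:cons} now give
\begin{multline*}
\frac{d\F}{ds}=-\int\St_{kl}(D_ku,D_lu)+\int B'\cdot\omega
-\int_\T\partial_sc\,d\sigma\\
-\int(Z-\nabla\bar p)\cdot(j-\bar v)
+\int(|u|^2-1)\Big(\St\bar v\cdot\bar v+\frac\Lambda2\partial_s\bar p\Big).
\end{multline*}
The second line is negligible. This follows from Proposition
\ref{prop:fields}(b) and the bound
$\int_{T_{4\delta}}|j-\bar v|\le C\delta\Lambda^2$.

\step{2: reduction to regular slices} Outside $T_r$ the first integral is
$O(\N)$. In $T_r$, by \eqref{eq:S},
\[
-m\,\St_{kl}(D_ku,D_lu)=\tfrac12\mu|D_\perp u|^2
+O\big(|D_\tau u|^2+d^2|D_\perp u|^2\big).
\]
The integral of the remainder is $O(\N)$, by Proposition \ref{prop:vort}(a).
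The slices outside $\G$ contribute $O(\N)$, by \eqref{eq:crude} and because
$|\partial_sc|\le C\Lambda$. Applying Proposition \ref{prop:vort}(b) to $B'$,
we obtain
\[
\frac{d\F}{ds}=\int_\G\Big[\frac12\int_{B_r}\mu|D_\perp u|^2
+2\pi B'_\sigma(\xi)-\partial_sc\Big]d\sigma+O(\N).
\]

\step{3: the cancellation} Since $\partial_sc_\delta=\frac\pi2\lambda$,
\[
\partial_sc=\pi\Lambda_*\mu_0+\mu_0c_\delta+\tfrac\pi2\mu_0+2\pi\partial_sa_0 .
\]
Use \eqref{eq:slice} with $\nu=\mu$, and \eqref{eq:B}. Up to a negligible term,
the bracket equals
\[
\mu(\xi)\Big(\frac\pi2-P\Big)+O\big(X+\Lambda|\xi|^2+\Lambda R_*^2\big).
\]
Finally $|\mu(\xi)|\le C(\lambda_*+|\xi|)$ and
$|P-\frac\pi2|\le C(\sqrt X+X)$. So the first term is
$O(\lambda_*^2+|\xi|^2+X)$, and we integrate over $\G$. \qed

\pf{Theorem \ref{thm:4}} We may assume $\mathcal E\le\eta_0\le1$. Then
$E_\eps(u^s)\le H_\eps(\Gamma(0))+1\le\Lambda^2$. By \eqref{eq:F1} and
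Proposition \ref{prop:flow}, $\F^*(0)\le C\mathcal E$. The fields
$\varphi(\sigma)\chi_1\nabla\sigma$ with $|\varphi|\le1$ have curl $O(1/r)$,
and testing against them gives $\fd(0)\le C\mathcal E/(\Lambda r)\le C\mathcal Er$.
If $\eta_0$ is small, both inequalities in \eqref{eq:boot} are strict at $s=0$.

The functions $\fd$ and $\F$ are continuous in time. Let $S_{\rm stop}\le S_0$
be the largest time up to which \eqref{eq:boot} holds. On $[0,S_{\rm stop}]$,
Propositions \ref{prop:key} and \ref{prop:dF} give
$d\F/ds\le C(\F^*+\mathcal E)$. Hence
\begin{equation}\label{eq:gronwall}
\F^*+\N+\Lambda\fd\le C\,\mathcal E\,e^{Cs}.
\end{equation}
For $C_0$ large and $\eta_0$ small, \eqref{eq:boot} thus remains strict as long
as $\mathcal Ee^{C_0s}\le\eta_0$. So \eqref{eq:gronwall} holds for all such $s$.

It remains to bound the flat norm by $\N$. Let $|\varphi|\le1$ and
$|\curl\varphi|\le1$. We have
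\[
\varphi(x+a)-\varphi(x)=\nabla\int_0^1a\cdot\varphi(x+ta)\,dt
+\int_0^1\curl\varphi(x+ta)\times a\,dt .
\]
Mollifying $\varphi$ at scale $\delta$ therefore changes it by a gradient plus
$O(\delta)$. The measures $\omega$ and $\delta_\Gamma$ are divergence free and
have mass $O(\Lambda^2)$, so we may assume that $\varphi$ has tame derivatives.
By \eqref{eq:gauge} and \eqref{eq:gauge2}, the field
$\Phi:=\varphi-\nabla(\chi f_\varphi)$ is bounded, and in $T_r$ it satisfies
$|\Phi_\perp|\le Cd$ and
$\Phi_\sigma=\varphi(\gamma)\cdot\partial_\sigma\gamma+O(d)$. Proposition
\ref{prop:vort}(b) gives
\[
|\langle\omega-2\pi\delta_\Gamma,\varphi\rangle|
\le C\Big(\int_\G|\xi|\,d\sigma+|\T\setminus\G|+\frac\N\Lambda\Big)
\le C\Big(\frac{L\N}\Lambda\Big)^{1/2}.
\]
The conclusion follows from \eqref{eq:gronwall}. \qed

\pf{Lemma \ref{lem:data}} Take $u^0:=fe^{i\Theta}$, where
$f:=f_\eps(d)/f_\eps(\delta_0)$ for $d<\delta_0$ and $f:=1$ elsewhere. Since
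$\omega(u^0)-2\pi\delta_\Gamma=\curl((f^2-1)v)$, the flat norm of this measure
is at most $\int(1-f^2)|v|\le CL\eps$. For $d<\delta_0$ we have
$v=\tau\times y/d^2+O(\sqrt\Lambda+|\log d|)$, so the energy in that region is
$\approx\int_\T m_0(\pi\log(\delta_0/\eps)+c_*)\,d\sigma$. We also have
$c_\delta=-\pi\log\delta_0+\frac12\int_{|y|<\delta_0}|\nabla_yl|^2$. By
Proposition \ref{prop:fields}(a), the energy outside is therefore
$\approx-\pi\int_\T m_0\log\delta_0\,d\sigma+\pi\int_\Gamma\A^\reg\cdot\tau$.
The two add up to $H_\eps(\Gamma)$. \qed

\pf{Lemma \ref{lem:res}} The bound on $\lambda_*$ follows from
$m_0^2=(1-hk_0\cdot b)^2+h^2|\nabla_zb|^2$. In the rest of the proof, each
$O(\cdot)$ also bounds the $s$-derivative at fixed $\sigma$.

Write $\tau\times k=\kappa\,\partial_z\gamma\times\partial_z^2\gamma/|\partial_z\gamma|^3$
and use $\partial_zb=\nabla_zb-(k_0\cdot b)\tau_0$. Expanding in $h$ gives
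\[
\tau\times k=\kappa\,\tau_0\times k_0
+h\kappa\,\tau_0\times\big(\nabla_z^2b+(k_0\cdot b)k_0\big)
+O(h)\tau_0+O(h^2).
\]
By Lemma \ref{lem:A}, $v^\reg(\gamma(\sigma))$ equals $O(1)$ plus the
Biot--Savart integrals over the other strands, restricted to parameters $z+t$
with $|t|$ less than a small constant. On such a strand,
\[
\gamma(\sigma)-\gamma(\sigma')=h(b-b')-t\tau_0+O(t^2+h|t|),\qquad
\partial_\sigma\gamma(\sigma')=\kappa'\tau_0+O(h+|t|),
\]
where $b$ and $b'$ are evaluated above $z$. Its contribution is thus
\[
\int\Big[\frac{\kappa'h\,\tau_0\times(b-b')}{2(h^2|b-b'|^2+t^2)^{3/2}}
+O\Big(\frac1{h+|t|}\Big)\Big]dt
=\frac{\kappa'}h\,\frac{\tau_0\times(b-b')}{|b-b'|^2}+O(\log\Lambda).
\]
By \eqref{LF}, the vector in \eqref{eq:R} is then $O(h)\tau_0+O(h^2\log\Lambda)$.
Since $\tau=\kappa\tau_0+O(h)$, its part normal to $\Gamma$ is
$O(h^2\log\Lambda)$. \qed

\pf{Theorems \ref{thm:1} and \ref{thm:2}} In Theorem \ref{thm:1}, \eqref{H}
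holds by compactness and $\mathbf f=0$. Lemma \ref{lem:res} gives
$\mathcal E\le\Sigma+C(\log\Lambda)^2/\Lambda$, and we apply Theorem
\ref{thm:4}.

In Theorem \ref{thm:2}, let $\psi^\eps$ solve \eqref{eq:circle} with
$\varrho=\varrho_\eps$, $\alpha_j=\kappa_j\sqrt\Lambda/\varrho_\eps$ and the same
initial value as $\psi$. The coefficients converge to those of \eqref{eq:KMD}.
So for small $\eps$, $\psi^\eps$ exists on $[0,S_0]$, and it converges smoothly
to $\psi$. Its bundle satisfies \eqref{H} uniformly, and lies at flat distance
$o(Lh)$ from that of $\psi$. Since $|k_0|=O(h)$, Lemma \ref{lem:res} gives
$\mathcal E\le\Sigma+C\Lambda^{-1/4}(\log\Lambda)^2$. Theorem \ref{thm:4} then
bounds the remaining error by $o(h\sqrt L)$. \qed

\pf{Theorem \ref{thm:3}} For a periodic orbit, \eqref{H} and the bounds of
Lemma \ref{lem:res} hold on $[0,\infty)$. In (i) we therefore have
$\mathcal E\le2\Lambda^{-1/2}$, and Theorem \ref{thm:4} applies with
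$c=1/(4C_0)$. We turn to (ii).

\step{1: a parametric resonance} Write $w_0=|w_0|e^{i\theta}$, with
$w_0(0)=\sqrt\beta$ and $\beta$ small. The conservation law and \eqref{eq:two}
give
\[
|w_0|^{-2}=\beta^{-1}+\sin^2\theta+O(\beta),\qquad
\dot\theta=|w_0|^{-2}+\sin^2\theta .
\]
The function $w_0(p+iq)\cos Nz$ solves the linearization of \eqref{eq:two} if
\[
\dot p=(N^2-\cos2\theta)\,q,\qquad
\dot q=-(N^2+2|w_0|^{-2})\,p+q\sin2\theta .
\]
Let $a:=\sqrt2-1$, so that $a(a+2)=1$, and let $a_1:=(3-\sqrt2)/(2\sqrt2)$. For
a large integer $N$ choose $\beta:=a/(N^2-a_1)$, that is,
$\beta N^2=a+a_1\beta$. With $\theta$ as the independent variable,
\begin{align*}
p'&=\big[a+\beta(a_1-a)-\beta(1-a)\cos2\theta+O(\beta^2)\big]q,\\
q'&=-\big[a+2+\beta(a_1-\sqrt2)+\beta\sqrt2\cos2\theta+O(\beta^2)\big]p
+\big[\beta\sin2\theta+O(\beta^2)\big]q .
\end{align*}
For $\zeta:=a^{-1/2}p+ia^{1/2}q$ this becomes, with a real constant $a_2$,
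\[
\zeta'=-i\zeta+\beta\big(\tfrac12\sin2\theta+ia\cos2\theta\big)\zeta
+\beta\big(ia_2-\tfrac12\sin2\theta-i\cos2\theta\big)\bar\zeta
+O(\beta^2|\zeta|).
\]
The choice of $a_1$ makes the first bracket have mean zero. The mean of the
second bracket times $e^{2i\theta}$ is $-3i/4$. The monodromy over one period
is therefore $\zeta\mapsto\zeta-\frac{3\pi i}2\beta\bar\zeta+O(\beta^2|\zeta|)$.
Its eigenvalues are $1\pm\frac{3\pi}2\beta+O(\beta^2)$. One of them exceeds
$1$, and this persists for nearby values of $\beta$.

\step{2: nonlinear growth} We use the argument of Guo and Strauss \cite{GS}.
Fix such a $\beta$. On the mode of wave number $N'$ the linearized equation is
\[
\dot\phi=i\big(\tfrac12-N'^2\big)\phi-i\big(\tfrac12+\bar w_0^{-2}\big)\bar\phi .
\]
Its monodromy has determinant one. An integration by parts in time shows that
its propagator over at most one period has norm $1+O(N'^{-2})$. So the largest
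Floquet exponent $\nu_*>0$ is attained at some wave number $N_*$, with a
solution $\phi_*$ such that $|\phi_*(s)|\simeq e^{\nu_*s}$. We have $N_*\ne0$,
because for $N'=0$ the periodic solution $\dot w_0$ forces both multipliers to
equal $1$. It also follows that the linearized flow grows at most like
$Ce^{3\nu_*t/2}$ in $H^3$ over any time interval of length $t$.

Let $w$ solve \eqref{eq:two} with $w(0)=w_0(0)+\iota'\phi_*(0)\cos N_*z$, where
$\iota'$ is a small multiple of $\iota$. The nonlinear remainder is quadratic
in $H^3$. Duhamel's formula and a continuity argument give
\[
\|w-w_0-\iota'\phi_*\cos N_*z\|_{H^3}\le C(\iota'e^{\nu_*s})^2
\]
as long as $\iota'e^{\nu_*s}$ is below a fixed constant. The solution stays
smooth and away from $0$ on this interval. Define $s_\iota$ by
$\iota'e^{\nu_*s_\iota}=c'$, with $c'$ small and independent of $\iota$. Then
$|\int w(s_\iota,z)\cos N_*z\,dz|\ge c''>0$, with $c''$ independent of $\iota$.

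\step{3: back to (GP)} Let $(z,Y)$ be normal coordinates around the carrier at
time $s_\iota$. Let $\chi_2$ be a cut-off equal to $1$ near $w_0(s_\iota)$ and
to $0$ near $-w_0(s_\iota)$. For a unit vector $e$ of the plane, set
\[
\varphi:=\cos(N_*z)\,\chi_2(Y/h)\,(Y\cdot e)\,\nabla z .
\]
This field and its curl are bounded uniformly in $\eps$ and $\iota$, and it
annihilates every axisymmetric measure. For a suitable $e$, Step 2 gives
$\langle\delta_{\Gamma(s_\iota)},\varphi\rangle\ge c''h$. Theorem \ref{thm:1},
applied on $[0,s_\iota]$, completes the proof. \qed

\appendix
\numberwithin{thm}{section}
\numberwithin{lem}{section}

\section{Vector potential of a bundle}\label{app:A}

Fix a cut-off $\chi_3$ equal to $1$ near $0$, with support in a small interval
depending only on $K_0$. For $x\in T_{4r}$ set
\[
\A^{\rm far}(x):=\frac12\int_\T\big(1-\chi_3(\sigma'-\sigma(x))\big)
\frac{\partial_\sigma\gamma(\sigma')}{|x-\gamma(\sigma')|}\,d\sigma',
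\]
where $\chi_3(\sigma'-\sigma)$ is zero if $\sigma$ and $\sigma'$ lie on
different circles.

\begin{lem}\label{lem:A}
In $T_{4r}$ we have $\A=-\ba\log d+\A^{\rm near}+\A^{\rm far}$, where $\ba$ and
$\A^{\rm near}$ are bounded by $\bar C$ in $C^6$, as functions of $(s,x)$, and
\[
\ba=\frac{m_0+m}2\,\nabla\sigma+\bar O(d^2).
\]
The field $\A^\reg:=\A^{\rm near}+\A^{\rm far}$ has tame derivatives and
satisfies
\[
|\A^\reg|\le\bar C\log\Lambda,\qquad|\nabla^q\A^\reg|\le\bar Ch^{-q}\quad(q=1,2).
\]
With $U$ as in Proposition \ref{prop:flow}, the same bounds hold for
$\D\A^\reg$ in $T_{2r}$, with $C$ in place of $\bar C$. Outside $T_r$ we have
$|\A|\le\bar C\log\Lambda$ and $|\nabla\A|+|\partial_s\A|\le\bar C/h$.
\end{lem}

\begin{proof}
The function $\sigma'\mapsto|x-\gamma(\sigma')|^2-d^2$ vanishes to second order
at $\sigma(x)$, with second derivative $2m_0m$. On the support of $\chi_3$ it
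is therefore the square of a smooth coordinate $t$, and
\[
\A-\A^{\rm far}=\frac12\int_{-1}^1\frac{F(s,x,t)}{\sqrt{d^2+t^2}}\,dt,\qquad
F(s,x,0)=\frac{\partial_\sigma\gamma}{\sqrt{m_0m}}=\sqrt{m_0m}\;\nabla\sigma,
\]
with $F$ smooth. Expand $F$ in powers of $t$ to a high order. The odd powers do
not contribute. By induction on $q$,
\[
\frac12\int_{-1}^1\frac{t^{2q}\,dt}{\sqrt{d^2+t^2}}
=-b_q\,d^{2q}\log d+(\text{a smooth function of }d^2),\qquad b_0=1 .
\]
Since $d^2$ is smooth, the Taylor remainder contributes a $C^6$ function. This
proves the first assertion, because
$\sqrt{m_0m}=\frac{m_0+m}2+\bar O(d^2)$.

On the support of the integrand of $\A^{\rm far}$, \eqref{H} gives
\[
|x-\gamma(\sigma')|\ge\bar C^{-1}\big(h+{\rm dist}(\varpi\sigma,\varpi\sigma')\big).
\]
The same holds for all $\sigma'$ when $x\notin T_r$ and $\gamma(\sigma)$ is a
nearest point to $x$. So $\int|x-\gamma|^{-1-q}d\sigma'$ is at most
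$\bar C\log\Lambda$ for $q=0$, and at most $\bar Ch^{-q}$ for $q\ge1$. This
gives the bounds that do not involve $\D$. Finally, $\D\sigma=0$ and
\[
\D\frac1{|x-\gamma|}=-\frac{(x-\gamma)\cdot(U(x)-U(\gamma))}{|x-\gamma|^3}.
\]
The field $U$ is globally Lipschitz, and $\nabla^2U$ is bounded in $T_{2r}$.
For $q=0,1$ the $q$-th derivatives of this kernel are thus
$O(|x-\gamma|^{-1-q})$, and for $q=2$ they are
$O(|x-\gamma|^{-3}+|x-\gamma|^{-2})$. The bounds on $\D\A^\reg$ follow.
\end{proof}

\section{Jacobian estimates}\label{app:B}

We recall three planar results and derive the three-dimensional estimate used
above. For $\Omega\subset\R^2$ and $u\in H^1(\Omega,\C)$, let
$Ju:=(i\partial_1u,\partial_2u)$, and let $E$ be the Ginzburg--Landau energy of
$u$ in $\Omega$ with parameter $\eps$. The norm of $\dot W^{-1,1}(\Omega)$ is
dual to $\|\nabla\varphi\|_\infty$ on Lipschitz functions vanishing on
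$\partial\Omega$. In the three theorems and in \eqref{eq:JS}, the constants
are absolute. The first two theorems are also recalled in
\cite[Appendix B]{JSleap}.

\begin{thm}[{\cite[Theorem 1.3]{JSp}}]\label{thm:lower}
If $\Omega=B_\rho$ and $\|Ju-\pi\delta_0\|_{\dot W^{-1,1}(B_\rho)}<\rho/4$, then
\[
E\ge\pi\log\frac\rho\eps+c_*-\frac C\rho\Big(\eps\sqrt{\log\tfrac\rho\eps}
+\|Ju-\pi\delta_0\|_{\dot W^{-1,1}(B_\rho)}\Big).
\]
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{JSp}}]\label{thm:novortex}
If $\Omega$ is bounded and $E<\pi|\log\eps|$, then
$\|Ju\|_{\dot W^{-1,1}(\Omega)}\le C\eps Ee^{E/\pi}$.
\end{thm}

\begin{thm}[{from \cite[Theorems 4.1 and 6.1]{SS}}]\label{thm:balls}
Let $\Omega$ be convex with diameter at most $1$, let $\eps$ be small, and let
$E\le\eps^{-1/100}$. Then there are points $a_i\in\Omega$ and integers $d_i$
such that
\[
\sum|d_i|\le\frac E{0.6\,\pi|\log\eps|},\qquad
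\Big\|Ju-\pi\sum d_i\delta_{a_i}\Big\|_{\dot W^{-1,1}(\Omega)}
\le C\eps^{1/3}(1+E).
\]
\end{thm}

This is the vortex ball construction with $\alpha=3/4$ and total radius
$\eps^{1/3}$. For $D=\sum|d_i|$, it gives $D\le CE/|\log\eps|$ and
$E\ge\pi D(\log(\eps^{-2/3}/D)-C)$.

For such $\Omega$, any $u\in H^1(\Omega,\C)$ and any Lipschitz $\varphi$
vanishing on $\partial\Omega$, it follows that
\begin{equation}\label{eq:JS}
\Big|\int\varphi\,Ju\Big|\le\frac{2E}{|\log\eps|}\,
\mathbf 1_{\{E\ge|\log\eps|\}}\,\|\varphi\|_\infty
+C\eps^{1/200}E\,\|\nabla\varphi\|_\infty .
\end{equation}
Indeed, we use Theorem \ref{thm:novortex} if $E\le1$, and Theorem
\ref{thm:balls} if $1\le E\le\eps^{-1/100}$. For larger $E$ we integrate by
parts and use $\int|j|\le C(\sqrt E+\eps E)$.

The next lemma is a covariant form of the product estimate of Sandier and
Serfaty \cite{SSprod}, with a non-sharp constant and a small remainder. As in
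Section \ref{sec:strategy}, $D=\nabla-i\bar v$, and we write
$D_\be=\be\cdot D$.

\begin{lem}\label{lem:prod}
Let $E_\eps(u)\le\Lambda^2$, and let $\be,\be'$ be vector fields on $\R^3$ with
tame $W^{1,\infty}$ norms. Then
\[
\Big|\int\omega\cdot(\be\times\be')\Big|\le\frac{\bar C}\Lambda
\int_{\{\be\times\be'\ne0\}}\big(|D_\be u|^2+|D_{\be'}u|^2\big)+O(\Lambda^{-10}).
\]
\end{lem}

\begin{proof}
Take a partition of unity $(\varphi_Q)$ subordinate to cubes $Q$ of side
$\Lambda^{-M}$ with bounded overlap, where $M$ is large. We have
$\int|\omega|\le C\Lambda^2$, and $\int|Du|^2$ is tame. So replacing $\be$ and
$\be'$ in each cube by their values $\be_Q$ and $\be'_Q$ at its centre costs
$O(\Lambda^{-10})$, on either side of the inequality. At the same cost we
discard the cubes where $|\be_Q\times\be'_Q|\le\Lambda^{-12}$. The remaining
cubes lie in $\{\be\times\be'\ne0\}$.

Slice such a cube by the planes $x_0+t_1\be_Q+t_2\be'_Q$. In the variables
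$(t_1,t_2)$, the Jacobian of $u$ is $\frac12\omega\cdot(\be_Q\times\be'_Q)$.
Each section is convex, and its diameter is an arbitrarily large negative power
of $\Lambda$ if $M$ is large. Let $E$ be the planar energy of the section with
parameter $\sqrt\eps$, and let
\[
E':=\int\Big(|D_{\be_Q}u|^2+|D_{\be'_Q}u|^2+\frac{(1-|u|^2)^2}\eps\Big)dt_1\,dt_2 .
\]
Since $\bar v$ is tame and $|u|^2\le2+(1-|u|^2)^2$, we have $E\le E'+1$. Hence
$E\,\mathbf 1_{\{E\ge\Lambda/2\}}\le2E'$. Apply \eqref{eq:JS} to $\varphi_Q$,
with $\sqrt\eps$ in place of $\eps$, then integrate over the planes and sum
over the cubes. The potential term in $E'$ contributes $O(\eps\Lambda^2)$. The
last term of \eqref{eq:JS} contributes $\eps^{1/400}E_\eps(u)$ times a tame
factor.
\end{proof}

\end{document}
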